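# The Best Subelliptic Estimate in Levi Corank Two and on Special Domains

Claude

*Autonomous unpublished manuscript*

**Abstract.** For a subelliptic estimate of prescribed order in the $\bar\partial$-Neumann problem, Catlin gave a necessary condition in terms of holomorphic discs and a sufficient condition in terms of plurisubharmonic weights. We prove that the disc condition, the weight condition and the estimate are equivalent, with the same order and without any loss, at every point where the Levi null space has dimension at most two. This covers every smooth bounded pseudoconvex domain in $\mathbb C^3$. The equivalence also holds in every dimension for special domains, with defining functions depending on all the variables. At a real-analytic point of finite type in either class there is a best subelliptic estimate, and its order is rational.

AMS Subject Classification: 32W05, 32T25, 32T27, 32U05.

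Keywords: subelliptic estimates, finite type, special domains, plurisubharmonic envelopes, Segre varieties.

## §1. Introduction

Let $\Omega=\{r<0\}$ be a smooth bounded pseudoconvex domain in $\mathbb C^n$. A *subelliptic estimate of order $\varepsilon$* holds at $P_0\in\partial\Omega$ if
$$\|\alpha\|_\varepsilon^2\lesssim\|\bar\partial\alpha\|^2+\|\bar\partial^*\alpha\|^2+\|\alpha\|^2$$
for all smooth $(0,1)$-forms $\alpha$ in the domain of $\bar\partial^*$ supported near $P_0$. Here $\|\cdot\|_\varepsilon$ is the Sobolev norm of order $\varepsilon$.

Kohn [Ko79], using [DF78], obtained such estimates at real-analytic points of finite type by his algorithm of multipliers. Catlin [Ca83, Ca84, Ca87] proved that in the smooth case some estimate holds exactly when the D'Angelo type is finite. For *special domains*
$$r=\operatorname{Re}x_n+\sum_j|f_j(x_1,\dots,x_n)|^2,\qquad f_j\text{ holomorphic},\quad f_j(P_0)=0,$$
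the multiplier algorithm was made effective by Siu [Si10] and Kim–Zaitsev [KZ21] when the $f_j$ do not involve $x_n$, and by Siu [Si23] in general. The resulting orders are explicit but far from optimal.

Behind this work lies the question of exactly which estimates hold. In $\mathbb C^2$ the answer is classical: the best order is the reciprocal of the type, and it is attained. From $\mathbb C^3$ on, the type does not determine the order. Catlin and D'Angelo [CD10, Th.7.2] even give smooth examples in $\mathbb C^3$ on which the supremum of the orders is not attained.

Sharp results are known for convex domains [Mc92] and for certain regular coordinate domains [CC08]. The closest earlier work is that of Dall'Ara and Mongodi [DM23]. They determine the supremum of the orders for a class of dilation-invariant special domains of dimension at most five.

Knowing the supremum does not decide whether the estimate of that order holds. We decide this for each individual $\varepsilon$, in the two classes of the abstract. The difficulty is that a construction passing through all dyadic scales between $\delta$ and $1$ can lose a power of $\log(1/\delta)$. Ours uses a bounded number of rescalings.

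## §2. Statement of Results and Plan of the Proof

A *disc* is a holomorphic map $\gamma$ from the unit disc to $\mathbb C^n$. Its *size* is $|\gamma'(0)|$. It is *tame* if $|\gamma'|\le2|\gamma'(0)|$ everywhere. We assume throughout that one of the following holds.

**(A)** $n\ge3$, and the null space of the Levi form at $P_0$ has dimension at most two.

**(B)** Near $P_0$ the domain is special.

**(2.1) Main Theorem.** *For $0<\varepsilon\le\frac12$ the following are equivalent.*

*(i) A subelliptic estimate of order $\varepsilon$ holds at $P_0$.*

*(ii) There are a neighborhood $U$ of $P_0$ and a constant $C$ such that every disc $\gamma$ in $U$ satisfies*
$$|\gamma'(0)|\le C\,(\sup|r\circ\gamma|)^{\varepsilon}.$$

*(iii) There are a neighborhood $U$ of $P_0$ and $c>0$ with the following property. For every small $\delta>0$ there is a smooth plurisubharmonic function $\lambda$ on $U\cap\bar\Omega$ with $|\lambda|\le1$ whose complex Hessian is at least $c\,\delta^{-2\varepsilon}$ on $U\cap\{-\delta\le r\le0\}$.*

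**(2.2) Theorem.** *If in addition $\partial\Omega$ is real-analytic and of finite type at $P_0$, then there is a rational number $a>0$ such that a subelliptic estimate of order $\varepsilon>0$ holds at $P_0$ if and only if $\varepsilon\le a$.*

The number $a$ is the growth exponent of the largest algebraic disc, of a fixed degree, in $\{|r|\le\delta\}$ near $P_0$. See (8.2).

**(2.3) Results quoted.** We use Hörmander's $L^2$ estimates, elementary semialgebraic geometry [BCR98], and the following.

- (R1) If (i) holds, there is a neighborhood of $P_0$ with this property: whenever tame discs in it have sizes $s\to0$ and $\sup|r\circ\gamma|=O(s^\eta)$, one has $\eta\le1/\varepsilon$ [Ca83, Th.3].
- (R2) Condition (iii) implies (i) [Ca87, Th.2.2]. Finite type implies (i) for some $\varepsilon$ [Ca87].
- (R3) If (i) holds, the canonical solution $f$ of $\bar\partial f=\alpha$ satisfies $\|\chi f\|_\varepsilon\lesssim\|\alpha\|$, for a fixed cutoff $\chi$ equal to $1$ near $P_0$ [Ko79, Th.1.13].
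- (R4) If a bounded pseudoconvex open set lies in $\{|x_1|<s\}$, a holomorphic function $f$ on its slice $x_1=0$ has a holomorphic extension $F$ with $\|F\|\le Cs\|f\|$, where $C$ is absolute [OT87].
- (R5) A positive globally subanalytic function $R(\delta,\varrho)$ satisfies $R\sim c(\varrho)\delta^{a(\varrho)}$ as $\delta\to0$, where $a(\varrho)$ is rational and takes finitely many values [Mi94, Prop.5.2].

Note that (R1) controls only exponents. It does not give (ii), which also excludes, for instance, discs of size $\delta^\varepsilon\log(1/\delta)$ in $\{|r|\le\delta\}$.

**(2.4) Plan.** The argument has four parts.

1. An envelope measures the best weight on a boundary strip and obeys a maximum principle (§3).
2. On a special domain, this principle yields a long analytic polyhedron and hence a disc (§5).
3. In corank two, the disc is found by a descent on a vanishing order (§§6–7). This is the main step.
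4. The discs so obtained give sufficiency (§8) and also necessity without loss (§9).

Several ingredients have well-known sources. The use of envelopes is in the spirit of Sibony [Sb87]. The stratification in (7.2) follows Diederich–Fornæss [DF78]. The choice of curve in (7.3) is a polarized form of the Tschirnhaus transformation, related to the boundary systems of [Ca84]. The test forms of §9 follow the scheme of [Ca83] and [FS98].

## §3. The Envelope on a Boundary Strip

Fix a small ball $U$ centered at $P_0$ and put $K=K_\delta=\bar U\cap\{|r|\le\delta\}$. Let $\mathcal P$ be the set of continuous plurisubharmonic functions, defined near $K$, which are at most $-|x|^2$ on $K$. Their supremum $P$ is lower semicontinuous on $K$. Define
$$t^2=t(\delta)^2=\max_K\,(-|x|^2-P),\qquad v=t^{-2}(-|x|^2-P).$$
Then $v$ is upper semicontinuous, $0\le v\le1$, and $v(p)=1$ at some $p\in K$. We set $v=0$ off $K$.

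**(3.1) Lemma.** *Every disc in $K_\delta$ has size at most $t(\delta)$. If $t(\delta)\lesssim\delta^\varepsilon$ for small $\delta$, then (ii) and (iii) hold.*

*Proof.* For a disc $\gamma$ in $K$ and $h\in\mathcal P$, the submean inequality gives $h(\gamma(0))\le-|\gamma(0)|^2-|\gamma'(0)|^2$. This proves the first assertion, and (ii) follows from it. It also shows that $t>0$.

Suppose $t(\delta)\le M=C\delta^\varepsilon$. By compactness, a finite maximum of elements of $\mathcal P$ gives $h\in\mathcal P$ with $h>-|x|^2-2M^2$ on $K$. Smoothing $(h+|x|^2)/(3M^2)$ produces $\lambda$ with $|\lambda|\le1$ and Hessian $\gtrsim\delta^{-2\varepsilon}$ on $K$.

On $U\cap\bar\Omega$, pseudoconvexity gives
$$\partial\bar\partial r(\xi,\bar\xi)\ge-C|r||\xi|^2-C|\xi||\partial r(\xi)|.$$
Hence the Hessian of $e^{r/\delta}$ is bounded below on $K\cap\bar\Omega$, independently of $\delta$. The function $\lambda+20e^{r/\delta}$ exceeds $11$ where $r\ge-\delta/2$ and is less than $9$ where $r=-\delta$. Take its regularized maximum with $10$, extend by $10$, and normalize. This gives (iii). ∎

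**(3.2) Lemma (maximum principle).** *Let $v(x_0)>0$, and let $\psi$ be a $C^2$ function whose complex Hessian at $x_0$ is strictly larger than that of $|x|^2/t^2$. Then $v+\psi$ has no local maximum on $K$ at $x_0$.*

*Proof.* Suppose it has one. For small $\eta>0$ the function
$$h=t^2\psi-|x|^2-\eta|x-x_0|^2+\text{const}$$
is plurisubharmonic near $x_0$, and $h-P$ has a strict local maximum on $K$ at $x_0$. Choose the constant so that $h(x_0)=P(x_0)<-|x_0|^2$.

For a small ball $B$ about $x_0$ and a small $\eta'>0$, we have $h+\eta'\le-|x|^2$ on $\bar B$ and $h+\eta'<P$ on $K\cap\partial B$. By compactness some $h_1\in\mathcal P$ exceeds $h+\eta'$ on $K\cap\partial B$. The function equal to $\max(h_1,h+\eta')$ in $B$ and to $h_1$ outside $B$ belongs to $\mathcal P$. It exceeds $P$ at $x_0$, a contradiction. ∎

From now on we work with sequences. We suppress their index and pass to subsequences freely. Constants in $\lesssim$ and $O(\cdot)$ are independent of the index, and $A\ll B$ means $A/B\to0$.

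**(3.3) Key Proposition.** *For each integer $d\ge2$ there is $N$ with the following property. Let $\delta\to0$ and $s\to0$ be sequences with*
$$s^d\le\delta,\qquad s\le t(\delta).$$
*Then, along a subsequence, there are tame discs $\gamma$ within distance $O(s)$ of $\bar U$ such that*
$$|\gamma'(0)|\gtrsim s,\qquad\sup|r\circ\gamma|\lesssim\delta.$$
*Their components are algebraic functions of degree at most $N$.*

Tameness can be ignored in the proof. A disc of diameter $O(s)$ and size $\gtrsim s$ becomes tame on a fixed smaller disc. We may also assume $\delta\le s^2$, since otherwise a complex tangent line through $p$ gives the disc.

## §4. Algebraic Functions of Bounded Degree

A sequence of holomorphic functions $f$ has *bounded degree* if each satisfies an equation $Q(x,f(x))=0$ with $Q\neq0$ a polynomial of bounded degree. By elimination, this property is preserved by sums, products, derivatives, composition and the implicit function theorem. The new degree bound depends only on the old bounds and the number of variables.

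The next lemma is a form of the Bernstein inequality for algebraic functions [RY97].

**(4.1) Lemma.** *Let $f$ be a sequence of bounded degree on a connected open set $G\subset\mathbb C^k$. Suppose it is uniformly bounded on a nonempty open subset or, when $k=1$, on a real segment. Then a subsequence converges locally uniformly on $G$.*

*Proof.* Normalize the polynomials so that $Q\to Q_\infty\ne0$. Let $Z$ be the zero set of the leading coefficient of $Q_\infty(x,y)$ with respect to $y$.

Take a small closed ball in $G\setminus Z$. On it the roots of $Q_\infty(x,\cdot)$ have modulus less than some $L$. Far out in the sequence, $Q(x,y)\neq0$ on this ball for $|y|=2L$. Thus either $|f|<2L$ on the whole ball or $|f|>2L$ on the whole ball.

If the sequence is bounded at one point of the ball, its limit values there are roots of $Q_\infty$. The first alternative then holds eventually. The set $G\setminus Z$ is connected and contains a point where the sequence is bounded, so the sequence is locally bounded on it. The maximum principle extends the bound across $Z$. ∎

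For a real-analytic function $f$ we write $f(x;\bar y)$ for its complexification. Bounds, degrees and convergence of real-analytic functions will always refer to complexifications. We say that $f$ has *no pure terms at $q$* if $f(\cdot\,;\bar q)$ and $f(q;\cdot)$ vanish identically.

## §5. Construction of Discs on Special Domains

We prove (3.3) under (B). Write $f=(f_j)$, and let $v(p)=1$. Define the holomorphic maps
$$g=\frac{f-f(p)}{\sqrt\delta},\qquad h=\frac{x_n-p_n+2\langle f-f(p),f(p)\rangle}{\delta}.$$
Then
$$r-r(p)=\delta\,(\operatorname{Re}h+|g|^2).\tag{5.1}$$
On $K$ we therefore have $\operatorname{Re}h\le2$ and $|g|^2\le2+|h|$.

Let $\Pi$ be the component containing $p$ of
$$\{|x-p|<s/10,\ |h|<9,\ |g|<4\}.$$
We claim that $\bar\Pi$ meets the sphere $|x-p|=s/10$. If not, then $|h|=9$ on $K\cap\partial\Pi$. Consider
$$v+\frac{2|x-p|^2}{t^2}+\frac1{2|3-h|^2}\qquad\text{on }K\cap\bar\Pi.$$
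It equals $1+\frac1{18}$ at $p$. On $K\cap\partial\Pi$ it is at most $1+\frac1{50}+\frac1{72}$, which is smaller. Its maximum is therefore attained in $\Pi$. The last two terms total at most $\frac1{50}+\frac12$, so $v>0$ at the maximum point. The last term is plurisubharmonic, so this contradicts (3.2).

Let $\tilde g,\tilde h$ be the Taylor polynomials of $g,h$ of degree $d$ at $p$. Within distance $O(s)$ of $p$ the errors are $O(s^{d+1}/\delta)=o(1)$. Hence $p$ is connected to the sphere inside
$$\{|x-p|\le s/10,\ |\tilde h|\le10,\ |\tilde g|\le5\}.$$
These semialgebraic sets have bounded complexity. So the connection can be made by a semialgebraic path of bounded complexity.

On some piece of this path, one real coordinate runs monotonically through an interval of length $\gtrsim s$. Use that coordinate, divided by $s$, as the parameter. After a bounded subdivision, the components of the path are algebraic functions of bounded degree.

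Such functions have boundedly many singular points in the complex parameter plane. Thus the path extends to a holomorphic map $\gamma$ on a disc of radius $\gtrsim1$ centered on the parameter interval. At the center, $|\gamma'|\gtrsim s$.

The functions $(\gamma-p)/s$, $\tilde g\circ\gamma$ and $\tilde h\circ\gamma$ are bounded on a real segment. By (4.1) they are bounded on a smaller concentric disc. There $r\circ\gamma=O(\delta)$ by (5.1). This proves (3.3) under (B).

## §6. Tubes and Their Models in Levi Corank Two

Assume (A), with $U$ so small that the corank is at most two on $\bar U\cap\partial\Omega$. Let $v(p)=1$ and $p\to P_\infty$. Choose affine coordinates $(x_1,x_2,x',x_n)$, with $x'\in\mathbb C^{n-3}$, such that at $P_\infty$
$$dr=d\operatorname{Re}x_n,\qquad r_{x'\bar x'}=I.$$
When $n=3$ the variable $x'$ is absent. Let $\rho$ be the Taylor polynomial of $r$ of degree $d$ at $p$.

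**(6.1) The function attached to a base point.** Let $q=p+O(s)$. The equation $\rho(x;\bar q)=\rho(q)$ defines the Segre hypersurface $x_n=b_q(x_1,x_2,x')$ through $q$. The function
$$\Phi_q=\rho(x_1,x_2,x',b_q)-\rho(q)$$
has no pure terms at $q$. The equations
$$\partial_{\bar x'}\Phi_q(x_1,x_2,x';\bar q)=0$$
define $x'=g_q(x_1,x_2)$ through $q$. Put
$$\varphi_q=\Phi_q(x_1,x_2,g_q),\qquad E_q=(\partial_{x'}\Phi_q)(x_1,x_2,g_q).$$

By the implicit function theorem, these functions are defined on a fixed neighborhood, depend smoothly on $q$ with uniform bounds, and have bounded degree. Neither $\varphi_q$ nor $E_q$ has pure terms at $q$. For $E_q$, one half of this statement comes from $\Phi_q(\cdot\,;\bar q)=0$, and the other is the conjugate of the equation for $g_q$. At points tending to $P_\infty$,
$$\Phi_q(x_1,x_2,g_q+u)=\varphi_q+2\operatorname{Re}(u\cdot E_q)+|u|^2+o(|u|^2).$$

**(6.2) Tubes.** A *tube* with base point $q$ is a sequence of maps
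$$T(z,w)=(q_1+sz,\ a(z)+\tau w)$$
on a fixed neighborhood of $0\in\mathbb C^2$. Here $0<\tau\lesssim s$, and $a$ is holomorphic of bounded degree, with $a(0)=q_2$ and $a-q_2=O(s)$.

The tube has *level* $\Lambda$ and *model* $\varphi$ if
$$s^d\lesssim\Lambda\lesssim s^2,\qquad|r(q)|\lesssim\Lambda,\qquad\Lambda^{-1}\varphi_q\circ T\to\varphi\ \text{ near }0.$$
Its *chart* $\Psi(z,w,u,\zeta)$ is given by
$$(x_1,x_2)=T(z,w),\qquad x'=g_q(x_1,x_2)+\sqrt\Lambda\,u,\qquad x_n=b_q(x_1,x_2,x')+\Lambda\zeta.$$
The chart is an open embedding with constant Jacobian. Its derivatives are $O(s)$ on compact sets.

**(6.3) Lemma.** *The model $\varphi$ is plurisubharmonic. For $(z,w)$ near $0$ and all $(u,\zeta)$,*
$$\Lambda^{-1}\rho\circ\Psi\longrightarrow\kappa+\varrho,\qquad\varrho=\operatorname{Re}\zeta+|u|^2+\varphi(z,w),$$
*where $\kappa=\lim r(q)/\Lambda$. The functions $\Lambda^{-1}r\circ\Psi$ have the same limit in $C^2$.*

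*Proof.* The difference $r\circ\Psi-\rho\circ\Psi$ is $O(s^{d+1})=o(\Lambda)$ in $C^2$.

Let $e=O(s)$ be the supremum of $|E_q\circ T|$ on a small closed polydisc. Form the chart with $\Lambda^*=\max(\Lambda,e^2)$ in place of $\Lambda$. By (4.1), the rescaled defining functions converge to
$$\kappa^*+\operatorname{Re}\zeta+|u|^2+2\operatorname{Re}(u\cdot E)+\varphi^*,$$
where $E=\lim E_q\circ T/\sqrt{\Lambda^*}$.

Pseudoconvexity passes to the limit, so this function is plurisubharmonic. Its complex Hessian in $(z,w)$ is affine in $u$ and nonnegative for every $u$. Hence $E$ is pluriharmonic. Since $E$ has no pure terms, $E=0$.

It follows that $e^2\ll\Lambda^*$. Thus $\Lambda^*=\Lambda$ eventually, and the lemma follows. ∎

In particular, *a tube of level $O(\delta)$ proves (3.3)*: the required disc is $z\mapsto\Psi(z,0,0,0)$.

For $y\in\mathbb C^2$ near $0$, let
$$\varphi^y=\varphi-2\operatorname{Re}\varphi(\cdot\,;\bar y)+\varphi(y).$$
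This is $\varphi$ with its pure terms at $y$ removed.

**(6.4) Lemma.** *Let $q'=\Psi(\xi)$, where the points $\xi$ converge to a point with $(z,w)$-component $y$ near $0$. Then $\Lambda^{-1}\varphi_{q'}\circ T\to\varphi^y$ near $y$.*

*Proof.* The construction (6.1) commutes with the triangular coordinate change $\Psi$ and with multiplication of $\rho$ by a positive constant. By the implicit function theorem, it is continuous in the defining function and the base point. Applied to $\kappa+\varrho$, it first gives $|u-u_0|^2+\varphi^y$, where $u_0$ is the $u$-component of $\lim\xi$. It then gives the surface $u=u_0$ and the function $\varphi^y$. ∎

## §7. Descent on the Vertical Order

For a model $\varphi$, define the *vertical order*
$$o(y)=\min\{j+k:\ j,k\ge1,\ \partial_w^j\bar\partial_w^k\varphi(y)\ne0\}.$$
It is upper semicontinuous and at least $2$. A *null graph of order $m$* is a germ of a holomorphic curve $w=\beta(z)$ on which $\varphi$ is harmonic and $o\equiv m$.

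**(7.1) Lemma.** *Let $\Gamma$ be a null graph of order $m$ through $y$. Then $\varphi^y$ vanishes to order $m$ along $\Gamma$. If $j,k\ge1$, $j+k=m$ and $\partial_w^j\bar\partial_w^k\varphi(y)\neq0$, then $\Gamma$ is the level curve through $y$ of the holomorphic function*
$$G^y=(\partial_w^{j-1}\bar\partial_w^k\varphi^y)(\cdot\,;\bar y).$$

*Proof.* Change $w$ to $w-\beta(z)$, so that $\Gamma=\{w=0\}$. Up to a pluriharmonic function,
$$\varphi=\sum_{1\le l<m}2\operatorname{Re}\big(c_l(z,\bar z)w^l\big)+O(|w|^m).$$
Suppose that $c_l$ is the first coefficient which is not holomorphic. Then
$$\varphi_{z\bar z}=O(|w|^l),\qquad\varphi_{w\bar w}=O(|w|^{m-2}),\qquad\varphi_{\bar zw}=l\,(\partial_{\bar z}c_l)\,w^{l-1}+O(|w|^l).$$
Since $2l-2<l+m-2$, this contradicts $|\varphi_{\bar zw}|^2\le\varphi_{z\bar z}\varphi_{w\bar w}$.

So $\varphi$ is $O(|w|^m)$ up to a pluriharmonic function, and consequently $\varphi^y=O(|w|^m)$. It follows that $G^y$ vanishes on $\Gamma$. Finally, $\partial_wG^y(y)\ne0$. ∎

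Call a tube *active* if $\Lambda\gg\delta$, $\liminf v(q)>0$ and $o(0)<\infty$. For an active tube, let
$$V(\xi_0)=\sup\big\{\limsup v(\Psi(\xi)):\ \xi\to\xi_0\big\},\qquad S=\{V>0\}.$$
Then $0\le V\le1$ and $0\in S$. Since $\Lambda\gg\delta$, we have $\kappa=0$ and $S\subset\{\varrho=0\}$.

**(7.2) Lemma.** *For an active tube, every neighborhood of $0$ contains a point of $S$ whose projection to $\mathbb C^2$ lies on a null graph.*

*Proof.* We first prove:

$(*)$ *Near a point $\xi_0\in S$ there is no smooth strictly plurisubharmonic function $\sigma$ vanishing on $S$.*

Suppose there is one. Let $\theta=V(\xi_0)$, and let $B$ be a small ball about $\xi_0$. Choose $L$ with $L|\xi-\xi_0|^2>2$ on $\partial B$. Put
$$\psi=A\sigma-L|\xi-\xi_0|^2.$$
The derivatives of $\Psi$ are $O(s)$, and $s\le t$. So for large $A$ the Hessian of $\psi$ exceeds those of all the functions $|\Psi|^2/t^2$ on $\bar B$.

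Let $W=B\cap\{A|\sigma|<\theta/3\}$. On $\bar W$ we have $\psi\le\theta/3$. On $\partial W$ we have $V+\psi\le\theta/3$, because a point of $\partial W$ lies either on $\partial B$ or outside $S$. At $\xi_0$ we have $V+\psi=\theta$.

Along a subsequence, $v\circ\Psi+\psi$ therefore attains its maximum over $\bar W$ at an interior point where $v>0$. This contradicts (3.2) and proves $(*)$.

Now restrict to the given neighborhood, shrunk so that $o<\infty$ on it. Let $S'$ be the projection of $S$ to $\mathbb C^2$, and let $m$ be the minimum of $o$ on $S'$. Near a point of $S'$ where this minimum is attained, $o\le m$.

Inside that region choose an open set $O$ and a connected real-analytic submanifold $Y\subset O$, of least possible dimension, such that $\emptyset\ne S'\cap O\subset Y$. The case $Y=O$ is allowed.

Any real-analytic function on $Y$ which vanishes on $S'\cap O$ vanishes identically. Otherwise, take a point of $S'\cap O$ where its order is least. A suitable derivative of the function cuts out a smooth hypersurface of $Y$ containing $S'$ near that point, contrary to minimality. The same statement holds after shrinking $O$ about a point of $S'$. In particular, $o\equiv m$ on $Y$.

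Let $f_i$ be local real defining functions of $Y$. Suppose $\partial\bar\partial\varphi$ is positive definite on $T^{1,0}Y$ at a point of $S'$; this includes the case $T^{1,0}Y=0$. Then for large $A$ the function
$$\varrho+A\Big(\varrho^2+\sum f_i^2\Big)$$
contradicts $(*)$. So at every point of $S'\cap O$, the space $T^{1,0}Y$ contains a nonzero null vector of $\partial\bar\partial\varphi$. Three cases remain.

- *$\dim Y=2$.* The tangent plane is complex and null at the points of $S'$, hence everywhere. Thus $Y$ is a complex curve on which $\varphi$ is harmonic.
- *$\dim Y=3$.* Write $Y=\{f=0\}$. If the Levi form of $Y$ were nonzero at a point of $S'$, then $\pm f+\eta\varrho+A(\varrho^2+f^2)$ would contradict $(*)$, for small $\eta>0$ and large $A$. So $Y$ is Levi flat, and $\varphi$ is harmonic on its leaves.
- *$\dim Y=4$.* The determinant of $\partial\bar\partial\varphi$ vanishes identically. Since $o$ is finite and constant on an open set, $m=2$, and so $\varphi_{w\bar w}>0$. The closed form $\partial\bar\partial\varphi$ has constant rank one, and its kernel is integrable.

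In each case $Y$ is foliated by complex curves on which $\varphi$ is harmonic. No leaf is vertical, because $o<\infty$. The points where a leaf has vertical tangent therefore form a proper analytic subset of $Y$. Some point of $S'$ lies outside this subset, and the leaf through it is a null graph. ∎

For an active tube $T$, let $m(T)$ be the least integer which bounds the orders of all null graphs through points sufficiently near $0$. By (7.2), $2\le m(T)\le o(0)$.

**(7.3) Lemma (descent).** *From an active tube $T$ one obtains either a tube of level $O(\delta)$ with $o(0)<\infty$, or an active tube $T'$ with $m(T')<m(T)$.*

*Proof.* **The new base point and curve.** By (7.2), choose $\xi_0\in S$ whose projection $y$ lies on a null graph $w=\beta(z)$ of order $m\le m(T)$. Choose $\xi\to\xi_0$ so that the points $q'=\Psi(\xi)$ satisfy $\liminf v(q')>0$. Let $y'=(z',w')$ be the projection of $\xi$. By (6.4),
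$$f:=\Lambda^{-1}\varphi_{q'}\circ T\longrightarrow\varphi^y.$$

Take $j,k$ as in (7.1). Define the graph $w=\beta'(z)$ to be the level curve through $y'$ of
$$(\partial_w^{j-1}\bar\partial_w^kf)(\cdot\,;\bar y').\tag{7.4}$$
The functions $\beta'$ are defined on a fixed disc and have bounded degree. By (7.1) they converge to $\beta$.

**The new scale.** Expand
$$f\big(z'+z,\ \beta'(z'+z)+w\big)=\sum_{\mu,l}c_{\mu l}(z,\bar z)\,w^\mu\bar w^l.$$
By (7.1), $c_{\mu l}\to0$ for $\mu+l<m$, whereas $c_{jk}(0)$ has a nonzero limit. Let $\|\cdot\|$ be the supremum norm on a fixed small closed bidisc in the variables $(z,\bar z)$. Put
$$\sigma=\max\Big\{(\delta/\Lambda)^{1/m},\ \max_{\mu+l<m}\|c_{\mu l}\|^{1/(m-\mu-l)}\Big\}.$$
Then $\sigma\to0$. Define
$$T'(z,w)=T\big(z'+z,\ \beta'(z'+z)+\sigma w\big),\qquad\Lambda'=\Lambda\sigma^m\ge\delta.$$

The coefficients of $\Lambda'^{-1}\varphi_{q'}\circ T'$ are $c_{\mu l}\,\sigma^{\mu+l-m}$. Those with $\mu+l<m$ are bounded on the bidisc, so by (4.1) they converge on a larger bidisc. The terms with $\mu+l>m$ tend to zero by the Cauchy estimates.

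Thus $T'$ is a tube with base point $q'$ and level $\Lambda'$. Its model $\varphi'$ is a polynomial of degree $m$ in $(w,\bar w)$, and the coefficient of $w^j\bar w^k$ is nonzero at $z=0$. In particular $o\le m$ near $0$. If $\Lambda'=O(\delta)$, we have the first alternative.

**The order drops.** Otherwise $\Lambda'\gg\delta$, and $T'$ is active. The model then has two further properties.

(a) Its terms of degree less than $m$ in $(w,\bar w)$ do not all vanish. This follows from the choice of $\sigma$.

(b) The function $G^0$ formed from $\varphi'$ is constant on $\{w=0\}$. This follows from the choice of $\beta'$ in (7.4).

Suppose that null graphs of $\varphi'$ of order $m$ pass through points $y_\ell\to0$. By (7.1) they are pieces of the level curves of $G^{y_\ell}$ through $y_\ell$. These level curves are graphs over a fixed disc, and by (b) they converge to $\{w=0\}$.

The function $(\varphi')^{y_\ell}$ vanishes to order $m$ along the $\ell$-th curve near $y_\ell$. By analytic continuation it does so along the entire graph. Since $\varphi'$ has no pure terms at $0$, we have $(\varphi')^{y_\ell}\to\varphi'$. Hence $\varphi'$ vanishes to order $m$ along $\{w=0\}$, contradicting (a). Therefore $m(T')<m$. ∎

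**(7.5) Proof of the Key Proposition under (A).** Start with
$$T(z,w)=(p_1+sz,\ p_2+sw).$$
Let $\Lambda_0=O(s^2)$ be the supremum of $|\varphi_p\circ T|$ on the complexified unit polydisc. If $\Lambda_0=O(\delta)$, then $T$ has level $\delta$ and we are done.

Otherwise $\Lambda_0\gg\delta$. By (4.1), $T$ has level $\Lambda_0$ and a nonzero model $\varphi$ without pure terms.

This model satisfies an equation $Q(\cdot,\varphi)=0$ whose degree is bounded in terms of $n$ and $d$. After dividing $Q$ by a power of its last variable, we may assume $Q(\cdot,0)\not\equiv0$. Then $\varphi$ divides $Q(\cdot,0)$, so its order at $0$ is bounded in terms of $n$ and $d$.

After a generic linear change of $(x_1,x_2)$, this order equals $o(0)$, and $T$ is active. Apply (7.3) repeatedly. After at most $o(0)$ steps we reach a tube of level $O(\delta)$.

The number of steps is bounded in terms of $n$ and $d$. The same is therefore true of the degree of the resulting disc. ∎

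## §8. Sufficiency and the Best Estimate

**(8.1) Proof that (ii) implies (iii) and (i).** Take the ball $U$ of §3 smaller than the neighborhood in (ii). Suppose that $t(\delta)\gg\delta^\varepsilon$ along a sequence $\delta\to0$. Put
$$s=\min\big(t(\delta),\delta^{\varepsilon/2}\big),$$
and choose $d\ge2/\varepsilon$. By (3.3) there are discs of size $\gtrsim s\gg\delta^\varepsilon$ on which $|r|\lesssim\delta$. This contradicts (ii).

Hence $t(\delta)\lesssim\delta^\varepsilon$. Now (3.1) gives (iii), and (R2) gives (i).

**(8.2) Proof of Theorem (2.2).** Suppose that $\partial\Omega$ is real-analytic near $P_0$ and that an estimate of some order $\varepsilon_0$ holds. By (R2) this is the case at a point of finite type. Fix $d\ge2/\varepsilon_0$ and the corresponding $N$ from (3.3).

Let $R(\delta,\varrho)$ be the supremum of the sizes of tame discs in
$$\{|r|\le\delta,\ |x-P_0|<\varrho\}$$
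whose components are algebraic of degree at most $N$.

These discs belong to a semialgebraic family. Indeed, take a cylindrical decomposition of the zero set of the general polynomial of degree $N$, with its coefficients as parameters. The graph of a component of a disc is the closure of a union of cells in one fiber, and there are finitely many possible unions. Holomorphy and tameness are first-order conditions.

Thus $R$ is globally subanalytic for small $\delta$ and $\varrho$. By (R5) and monotonicity in $\varrho$, there is one rational number $a$ such that
$$R(\delta,\varrho)\sim c(\varrho)\,\delta^a$$
for all small $\varrho$. Complex tangent lines show that $a\le\frac12$.

Every order $\varepsilon$ for which an estimate holds satisfies $\varepsilon\le a$. Otherwise choose $a<a'<\varepsilon$, shrink the discs to size $\delta^{a'}$, and apply (R1). In particular $d\ge2/a$.

Now repeat (8.1) with $a$ in place of $\varepsilon$. The discs from (3.3) are among those defining $R$, so we obtain $t(\delta)\lesssim\delta^a$. By (3.1) and (R2), conditions (i), (ii) and (iii) hold with exponent $a$. They then hold with every smaller exponent. This proves (2.2).

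The argument also shows that (i) implies (ii) when the boundary is real-analytic. This completes the Main Theorem under (B).

## §9. Necessity Without Loss for Smooth Boundaries

It remains to prove that (i) implies (ii) under (A). First let $\varepsilon<\frac12$. Take $U$ so small that (R1) and (R3) apply near $\bar U$, and fix $d>2/\varepsilon$.

If (ii) fails, (3.1) gives a sequence $\delta\to0$ with $t(\delta)\gg\delta^\varepsilon$. Put $s=\min(t(\delta),\delta^{\varepsilon/2})$, so that $s\gg\delta^\varepsilon$.

**(9.1) A tube with finite vertical order.** We claim that there is a tube of level $\Lambda=O(\delta)$ with $o(0)<\infty$. The construction (7.5) supplies one unless $\Lambda_0=O(\delta)$.

In that case replace the base point $p$ by its nearest boundary point $q$. Since $q-p=O(\delta)$, the corresponding supremum $\Lambda_0$ is still $O(\delta)$.

If $\Lambda_0=O(s^d)$, the tube has level $s^d$. It then gives tame discs of size comparable to $s$ on which $r=O(s^d)$, contradicting (R1). Otherwise the tube has level $\Lambda_0$ and a nonzero model. A linear change of $(x_1,x_2)$ makes $o(0)$ finite, which proves the claim.

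Translate $\zeta$ in the chart so that $\kappa=0$.

**(9.2) A holomorphic function on a slice.** In the variables $\xi=(w,u,\zeta)$, put
$$\varrho_0=\operatorname{Re}\zeta+|u|^2+\varphi(0,w),\qquad D=\{\varrho_0<0\}.$$
Let $B$ be a small ball about $0$. Since $o(0)<\infty$, the zero set of $\Delta\varphi(0,w)$ has area zero.

Take a smooth cutoff equal to $1$ near this zero set, with support of small area. A multiple of its logarithmic potential gives a smooth subharmonic function $\theta(w)$ with $|\theta|<\eta$ and $\Delta\theta=4$ near the zero set. Here $\eta>0$ is as small as we please. For large $A$, the function
$$\psi=\theta(w)-|w|^2-|u|^2+\operatorname{Re}(\zeta^2)+A\varrho_0+\tfrac14|\xi|^2$$
is strictly plurisubharmonic on $\bar B$.

We have $\operatorname{Re}(\zeta^2)=2(\operatorname{Re}\zeta)^2-|\zeta|^2$ and
$$(\operatorname{Re}\zeta)^2\le2\varrho_0^2+C(|w|^2+|u|^2)^2.$$
Since $B$ is small, it follows that $\psi\le\eta-\frac14|\xi|^2$ on $\bar B\cap\bar D$. For small $\eta$ we can therefore choose $c$ with
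$$\sup_{\partial B\cap\bar D}\psi<c<\psi(0).$$

By (6.3), far out in the sequence, $\max(\psi,c)$ extends by the constant $c$ to a plurisubharmonic function on the whole slice $\Omega\cap\{x_1=q_1\}$. These extensions are uniformly bounded. In the chart they are uniformly strictly plurisubharmonic near $0$.

Fix a point $\xi^*\in D$ in that neighborhood of $0$. Apply Hörmander's estimate on the slice to $\bar\partial$ of a cutoff at $\xi^*$. As the weight, use a large multiple of the extended function plus a cutoff of $2(n-1)\log|\xi-\xi^*|$. We obtain a holomorphic function $F_0$ on the slice with
$$F_0(\Psi(0,\xi^*))=1,\qquad\|F_0\|\lesssim J.$$
Here $J$ is the constant modulus of the Jacobian of $\Psi(0,\cdot)$.

**(9.3) The test form.** By (R4), $F_0$ extends to a holomorphic function $F$ on $\Omega\cap\{|x_1-q_1|<s\}$ with $\|F\|\lesssim sJ$. Let $\chi_1$ be a cutoff in the unit disc, equal to $1$ near $0$. The form
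$$\alpha=\chi_1\big((x_1-q_1)/s\big)\,F\,d\bar x_1$$
is $\bar\partial$-closed on $\Omega$, and $\|\alpha\|\lesssim sJ$. Let $f$ be the canonical solution of $\bar\partial f=\alpha$.

Take a fixed small polydisc $\Delta$ about $(0,\xi^*)$. By (6.3), $\Psi(\Delta)\subset\{-C\Lambda<r<0\}$. On $\Delta$,
$$\partial_{\bar z}(f\circ\Psi)=s\,F\circ\Psi.$$
Integrate this identity against a fixed radial test function centered at $(0,\xi^*)$. The Jacobian of $\Psi$ has modulus $sJ$, so the mean value property gives
$$s\lesssim\|f\circ\Psi\|_{L^2(\Delta)}=(sJ)^{-1}\|f\|_{L^2(\Psi(\Delta))}.$$
Since $\varepsilon<\frac12$, Hardy's inequality and (R3) give
$$\|f\|_{L^2(\Psi(\Delta))}\lesssim\Lambda^\varepsilon\|\chi f\|_\varepsilon\lesssim\delta^\varepsilon sJ.$$
Thus $s\lesssim\delta^\varepsilon$, a contradiction.

**(9.4) The case $\varepsilon=\frac12$.** By what has just been proved, (ii) holds with exponent $\frac25$. A Levi null vector at $P_0$ would give discs of size $s$ on which $r=O(s^3)$, contradicting this.

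So $P_0$ is strongly pseudoconvex, and we may take $r$ strictly plurisubharmonic near $P_0$. The submean inequality then gives $|\gamma'(0)|^2\lesssim\sup|r\circ\gamma|$, which is (ii). The Main Theorem is proved. ∎

## §10. Remarks on the Scope of the Results

The examples of [CD10, Th.7.2] show that real-analyticity cannot be omitted from (2.2). The Main Theorem accounts for this in $\mathbb C^3$: the estimate of the limiting order $\varepsilon$ fails exactly when the ratio $|\gamma'(0)|/(\sup|r\circ\gamma|)^\varepsilon$ is unbounded on discs in every neighborhood of $P_0$, however slowly it grows.

We have not proved the equivalence for general domains of Levi corank three or more. The corank assumption makes the vertical variable $w$ one-dimensional, so that finite vertical order excludes vertical null curves in (7.2). With several vertical variables this is no longer true, and the descent can stall. We also make no claim that Kohn's multiplier procedures reach the best order.
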